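\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\avg}{\operatorname{avg}}

\title{Affine twistor fibres and the $P=W$ identity\\ for hyperk\"ahler integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hyperk\"ahler metrics on algebraic integrable systems are described by Gaiotto, Moore and Neitzke, and by Tulli, through their twistor family of complex structures. For the Hitchin system the generic member of this family is a character variety, whose weight filtration matches the perverse filtration of the Hitchin map. We show that these phenomena follow from hyperk\"ahler geometry alone. Let $M$ be any complete hyperk\"ahler manifold which, in one complex structure, is a proper algebraic integrable system with a compatible scaling action. We prove that in an orthogonal complex structure $M$ is an affine variety, whose regular functions are the holomorphic functions of exponential growth, and that $P_m=W_{2m}=W_{2m+1}$. This establishes, for all such $M$, the general form of $P=W$ conjectured by de Cataldo, Hausel and Migliorini. Both filtrations turn out to measure the growth of $L^2$ norms of cohomology classes on large balls.
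\end{abstract}

\tableofcontents

\section{Introduction}

Two questions lie behind this paper. Both concern a hyperk\"ahler (HK) manifold $(M,g,I_1,I_2,I_3)$ such that $(M,I_3)$ is the total space of an algebraic integrable system $\pi:M\to B$.

The first is what $M$ becomes in its other complex structures $I_\zeta$. D.~Gaiotto, G.~Moore and A.~Neitzke \cite{GMN} construct metrics of this kind from holomorphic Darboux coordinates for $I_\zeta$. I.~Tulli \cite{Tul} encodes the $I_\zeta$ in a family of flat complexified Ehresmann connections, called a special Joyce structure. These descriptions are local on $B$. Globally, a generic twistor fibre $(M,I_\zeta)$ is expected to be an affine variety \cite{GMN2,KS}, with regular functions that grow exponentially, as the Darboux coordinates do. For the Hitchin system the affine variety is the character variety, supplied by non-abelian Hodge theory \cite{Hit,Sim}. For a general integrable system there is no moduli problem to supply it.

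The second question is how the two algebraic structures on $M$ are related. The map $\pi$ defines a perverse filtration $P$ on $H^*(M,\Q)$, and the affine variety defines a weight filtration $W$. M.~de Cataldo, T.~Hausel and L.~Migliorini conjectured that $P_m=W_{2m}$ for the Hitchin system \cite{dCHM}. This is now known for $\mathrm{GL}_r$ \cite{MS,HMMS}, and recent preprints prove it for $\mathrm{SL}_r$ in composite rank \cite{OAI} and for reductive groups with generic local monodromy \cite{Su}. These theorems concern specific moduli spaces. In \cite[\S4.4]{dCHM2} the same three authors conjectured, in informal terms, that the identity holds for all holomorphic symplectic varieties with a $\C^\times$-action that behave like a completely integrable system. An analogue for compact HK manifolds was proved in \cite{HLSY}.

We answer both questions for every smooth, proper, scale-invariant integrable system with a complete HK metric invariant under the unit circle (Definition \ref{def:system}). We assume no modular description, no BPS spectrum and no asymptotic behaviour of the metric, and the singular fibres are arbitrary. Theorem \ref{thm:main} says that the holomorphic functions of exponential growth make $(M,I_1)$ an affine variety, and that
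\[
P_mH^*(M,\Q)=W_{2m}H^*(M,\Q)=W_{2m+1}H^*(M,\Q).
\]

The link between the two filtrations is the Riemannian metric. Given a cohomology class, we ask how the least $L^2$ norm of a representative on a ball of radius $R$ grows with $R$. Computing in $I_3$, the exponent is given by $P$. Computing in $I_1$, it is given by $W$. Both computations rest on Lemma \ref{lem:comparison}: these local norms change by a controlled factor when the K\"ahler potential is changed by a bounded amount, with no assumption on curvature. This lets us replace the unknown metric by explicit models.

Several ideas come from earlier work. Lemma \ref{lem:comparison} localizes the classical fact that Hodge norms on a compact K\"ahler manifold depend only on the K\"ahler class. Reading weights from the growth of norms goes back to Schmid \cite{Sch}. We use the descriptions of $P$ by a Lefschetz operator and by linear sections from \cite{dCM1,dCM2}. Szab\'o \cite{Sz} approached $P=W$ for the Painlev\'e spaces through asymptotic analysis of harmonic bundles. Algebraicity is obtained from Demailly's criterion \cite{Dem}, which was applied to Grauert tubes in \cite{AB}. The combination of the John--Nirenberg and Bishop--Gromov inequalities in Section \ref{sec:infinity} follows Y.~Li's treatment of collapsing Calabi--Yau fibrations \cite{YLi}.

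We do not treat singular total spaces or systems without a scaling action, and the existence of the metric is a hypothesis.

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} collects the results that we quote from analysis and Hodge theory.
\item Section \ref{sec:systems} states the main theorem, determines the moment map at infinity, and constructs the affine variety.
\item Section \ref{sec:norms} computes the growth of $L^2$ norms in the two complex structures and completes the proof.
\item Section \ref{sec:examples} gives examples, and Section \ref{sec:joyce} returns to special Joyce structures.
\end{itemize}

\subsection{Conventions}
Metrics are positive definite. We put $\omega_a=g(I_a\cdot,\cdot)$ and $d^cu=-du\circ I$, with a subscript on $d^c$ if the complex structure needs naming. On a K\"ahler manifold $dd^cu(v,Iv)=\Hess u(v,v)+\Hess u(Iv,Iv)$, and $\Delta u$ is the trace of $\Hess u$. Metric balls are written $\mathbb B(x,s)$. The positive constants $c,C$ may change from line to line and do not depend on the point or on the large parameters $R,T,t$. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$.

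\section{Preliminaries}\label{sec:prelim}

\subsection{Analytic tools}

On a complete manifold of real dimension $2n$ with non-negative Ricci curvature the following hold, with constants depending only on $n$ and $p$ (see \cite{PLi}).
\begin{itemize}
\item[(BG)] $\vol\mathbb B(x,s)\ge (s/S)^{2n}\vol\mathbb B(x,S)$ for $s\le S$.
\item[(CY)] If $u>0$ is harmonic on $\mathbb B(x,s)$, then $|\nabla u|(x)\le Cu(x)/s$.
\item[(MV)] If $u\ge0$ is subharmonic on $\mathbb B(x,2s)$ and $p>0$, then $\sup_{\mathbb B(x,s)}u^p\le C\avg_{\mathbb B(x,2s)}u^p$.
\item[(WH)] There is $p>0$ such that $\avg_{\mathbb B(x,2s)}u^p\le C\inf_{\mathbb B(x,s)}u^p$ for every superharmonic $u\ge0$ on $\mathbb B(x,4s)$.
\end{itemize}

We use Demailly's criterion in the following form.

\begin{theorem}[{\cite[\S9]{Dem}}]\label{thm:demailly}
Let $X$ be a connected complex manifold of dimension $n$ with finite-dimensional cohomology. Let $\varphi$ be a smooth strictly plurisubharmonic (psh) exhaustion with $\int_X(dd^c\varphi)^n<\infty$. Suppose that $\mathrm{Ric}(dd^ce^\varphi)\ge-dd^c\psi$ for a continuous function $\psi\le C\varphi+C$. Then $X$ has the structure of an affine variety on which every holomorphic function $h$ with $\log|h|\le C\varphi+C$ is regular.
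\end{theorem}

In \cite{Dem} the regular functions are identified with the holomorphic quotients of functions of finite $\varphi$-degree. The functions in the statement have finite $\varphi$-degree.

\subsection{The perverse filtration}

Let $\pi:M\to\C^N$ be a proper morphism from a smooth quasi-projective variety of dimension $2k$. With the usual normalization \cite{MS},
\[
P_mH^j(M,\Q)=\operatorname{Im}\big(H^j(\C^N,{}^p\tau_{\le m+k}R\pi_*\Q)\to H^j(M,\Q)\big).
\]
For $0\ne\xi\in H^j(M,\Q)$, let $m$ be minimal with $\xi\in P_m$ and put
\begin{equation}\label{eq:level}
\ell(\xi)=k+m-j .
\end{equation}
By \cite[\S4.1]{dCM2}, $\ell(\xi)$ is the largest codimension of a general affine subspace $\Lambda\subset\C^N$ such that $\xi$ is non-zero on $\pi^{-1}(\Lambda)$.

Choose a smooth projective compactification $\overline M$ to which $\pi$ extends as a morphism $\bar\pi:\overline M\to\PP^N$.

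\begin{lemma}\label{lem:extension}
Suppose that $H^j(\overline M,\Q)\to H^j(M,\Q)$ is surjective. Then $\xi$ extends to a class $\bar\xi$ which vanishes on $\bar\pi^{-1}(\overline\Lambda)$, for a general linear subspace $\overline\Lambda\subset\PP^N$ of codimension $\ell(\xi)+1$.
\end{lemma}
\begin{proof}
Put $\ell=\ell(\xi)$. By \cite{BBD}, $R\bar\pi_*\Q\cong\bigoplus_b\mathcal P_b[-b]$, where the perverse sheaves $\mathcal P_b$ satisfy hard Lefschetz for the hyperplane class $\eta$. Write $\xi=\sum\xi_i$ with $\xi_i\in H^{-i}(\C^N,\mathcal P_{j+i})$. Only $0\le i\le\ell$ occur, by Artin vanishing and the definition of $\ell$. Each $\xi_i$ lifts to some $\bar\xi_i\in H^{-i}(\PP^N,\mathcal P_{j+i})$. As $\eta$ vanishes on $\C^N$, we may replace $\bar\xi_i$ by its primitive part. Then $\eta^{\ell+1}\bar\xi_i=0$.

Let $\mathcal P$ be perverse and $H$ a general hyperplane. Then $\mathcal P|_H[-1]$ is perverse, and the Gysin map $H^q(H,\mathcal P|_H[-1])\to H^{q+1}(\PP^N,\mathcal P)$ is injective for $q\ge1$, by Artin vanishing on $\PP^N\setminus H$. The restriction of $\bar\xi_i$ to $\overline\Lambda$ has degree $\ell+1-i\ge1$ for the perverse sheaf $\mathcal P_{j+i}|_{\overline\Lambda}[-\ell-1]$, and its iterated Gysin image is $\eta^{\ell+1}\bar\xi_i=0$. So this restriction is zero. Take $\bar\xi=\sum\bar\xi_i$ and apply proper base change.
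\end{proof}

\subsection{The weight filtration}\label{sec:weight}

Let $X$ be a smooth affine variety of dimension $n$, with a closed embedding $\mathbf x:X\to\C^s$. Resolving its projective closure gives a smooth compactification $\overline X$ whose boundary $E=\bigcup E_i$ has simple normal crossings and supports an ample divisor $\sum a_iE_i$ with all $a_i>0$. Let $s_i$ be the canonical section of $\mathcal O(E_i)$, and set
\[
r_i=-\log|s_i|^2,\qquad r=\sum a_ir_i .
\]
We choose the Hermitian metrics so that $r_i\ge1$ and $\omega_0=dd^cr$ extends to a K\"ahler form on $\overline X$. Then $r\approx\log(2+|\mathbf x|)$. We need three facts from \cite{Del}.
\begin{itemize}
\item[(W1)] A class in $W_{j+m}H^j(X)$ is represented by a closed form with at most $m$ logarithmic poles. Locally on $\overline X$, this is a sum of smooth forms multiplied by at most $m$ factors $dz_i/z_i$, where $E_i=\{z_i=0\}$.
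\item[(W2)] Put $E_I=\bigcap_{i\in I}E_i$ and $E_\emptyset=\overline X$. Let $\mathcal C$ be the \v Cech--de Rham complex of families $\gamma=(\gamma_I)$, where $\gamma_I$ is a germ along $E_I$ of a smooth form on $\overline X$. The inclusion of the compactly supported forms on $X$ as the component $I=\emptyset$ is a quasi-isomorphism. A class in $W_{j-m}H^j_c(X)$ is represented by a cocycle with $\gamma_I=0$ for $|I|<m$.
\item[(W3)] Under Poincar\'e duality, $W_{w-1}H^j(X)$ is the annihilator of $W_{2n-w}H_c^{2n-j}(X)$.
\end{itemize}

\section{Conical hyperk\"ahler integrable systems}\label{sec:systems}

\subsection{The main theorem}

\begin{definition}\label{def:system}
A \emph{conical HK integrable system} is a connected complete HK manifold $(M,g,I_1,I_2,I_3)$ of real dimension $2n=4k>0$, with the following data.
\begin{itemize}
\item The structure of a quasi-projective variety on $(M,I_3)$, and an algebraic $\C^\times$-action for which $\Omega=\omega_1+\mathrm i\omega_2$ has positive weight and the unit circle acts by isometries.
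\item A proper morphism $\pi=(\pi_1,\dots,\pi_N):M\to\C^N$ whose components are homogeneous of positive weight, and whose general fibre over $B=\pi(M)$ is connected and Lagrangian for $\Omega$.
\end{itemize}
\end{definition}

Fix $x_0\in M$. A function $h$ has \emph{exponential growth} if $|h(x)|\le Ce^{Cd(x_0,x)}$ for some $C$. The circle permutes the complex structures orthogonal to $I_3$ transitively, so it is enough to consider $I_1$.

\begin{theorem}\label{thm:main}
Let $M$ be a conical HK integrable system.
\begin{enumerate}
\item The $I_1$-holomorphic functions of exponential growth form a finitely generated algebra, and $(M,I_1)$ is the analytification of its spectrum $X$. The symplectic form $\omega_2+\mathrm i\omega_3$ is algebraic on $X$, with logarithmic poles at infinity.
\item The perverse filtration of $\pi$ and the weight filtration of $X$ satisfy
\[
P_mH^j(M,\Q)=W_{2m}H^j(X,\Q)=W_{2m+1}H^j(X,\Q)\qquad\text{for all }m,j .
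\]
\item If $\xi\in P_mH^j\setminus P_{m-1}H^j$, then for large $R$
\[
\inf\Big\{\int_{\mathbb B(x_0,R)}|u|^2\ :\ du=0,\ [u]=\xi\Big\}\approx R^{2(k+m-j)}.
\]
\end{enumerate}
\end{theorem}

We first set up notation. Let $\Phi_t$ be the action of the positive reals, parametrized so that $\Phi_t^*\Omega=e^t\Omega$, and let $Y$ be its generator. Then $\Phi_t^*\vol=e^{nt}\vol$, and $\pi_i\circ\Phi_t=e^{d_it}\pi_i$ with $d_i\in\Q_{>0}$. For a positive common multiple $a$ of the $d_i$, put
\[
\rho=\Big(\sum|\pi_i|^{2a/d_i}\Big)^{1/2a}.
\]
This function is proper, is smooth where it is positive, and satisfies $\rho\circ\Phi_t=e^t\rho$. We also regard $\rho$ as a function on $B$, and $\Phi_t$ as acting on $B$.

Since $I_3Y$ preserves $\omega_3$, the form $g(Y,\cdot)$ is closed. Every orbit has a limit as $t\to-\infty$. By the Bia\l ynicki-Birula decomposition, a dense Zariski open subset of $M$ is therefore an affine space bundle over a component of the fixed locus. So $H^1(M,\R)$ injects into the cohomology of that component, on which $g(Y,\cdot)$ vanishes. Thus $Y=\nabla\mu$ for a function $\mu$, the moment map. It increases along the flow, so it is bounded below, and we normalize $\mu\ge1$.

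As in \cite{Hit}, the identity $\iota_Y\omega_a=d_a^c\mu$ gives
\begin{equation}\label{eq:potential}
\omega_1=dd^c_1\mu,\qquad \mathcal L_Y\omega_3=dd^c_3\mu,\qquad \Delta\mu=n .
\end{equation}
The function $\mu(x)+n(s^2-y^2)/2$ is positive and harmonic on $M\times\{|y|<s\}$. Applying (CY) with $s=\sqrt{\mu(x)}$ gives
\begin{equation}\label{eq:gradient}
|\nabla\mu|^2\lesssim\mu .
\end{equation}
Hence $f:=\sqrt\mu$ is Lipschitz. Integrating $Yf\lesssim f$ along the flow gives $f\lesssim(1+\rho)^C$.

\subsection{The moment map at infinity}\label{sec:infinity}

The aim of this section is the following estimate. The constant $2$ in \eqref{eq:sharp} is what will produce a psh function of linear growth.

\begin{proposition}\label{prop:infinity}
We have $f\approx1+\rho\approx1+d(x_0,\cdot)$, and there is $\kappa>0$ such that
\begin{equation}\label{eq:sharp}
|\nabla\mu|^2\le2\mu+C\mu^{1-\kappa}.
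\end{equation}
\end{proposition}

Choose a weighted homogeneous polynomial $\delta$, non-zero on $B$, such that $B^\circ=B\cap\{\delta\ne0\}$ is smooth and $\pi$ is smooth over it. For $b\in B^\circ$ the fibre $M_b$ is a complex torus, with translations generated by Hamiltonian vector fields of functions on $B$. Averaging $\omega_3|_{M_b}$ over translations gives the flat K\"ahler form $\omega_b$ in the same class. Let $D_b$ be its diameter. Since $\Phi_t$ preserves $[\omega_3]$, it maps flat forms to flat forms, and $D_b$ is constant along the flow.

There are two probability measures on $M_b$: the Haar measure $m_b$, and $v_b=\omega_3^k/V$, where $V=\int_{M_b}\omega_3^k$ does not depend on $b$. The volume form of $M$ is a constant multiple of $(\Omega\wedge\overline\Omega)^k$, so it is preserved by the Hamiltonian flows. It therefore disintegrates as
\begin{equation}\label{eq:haar}
\vol=\int_{B^\circ}m_b\,d\nu(b),\qquad \nu=\pi_*\vol .
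\end{equation}
The form $\alpha_b=\iota_Y\omega_1|_{M_b}$ is the real part of a holomorphic $1$-form, so it is translation invariant. Put $K(b)=\frac12|\alpha_b|^2_{\omega_b}$.

\begin{lemma}\label{lem:K}
We have $K\circ\Phi_t=e^{2t}K$ and $K\approx\rho^2$. Moreover
\[
\int\mu\,dv_b=K(b)+O(1),\qquad \int|Y|^2dm_b\ge2K(b).
\]
\end{lemma}
\begin{proof}
Homogeneity follows from $\Phi_t^*\omega_1=e^t\omega_1$. Let $Y^\perp$ be the component of $Y$ normal to $M_b$. The normal bundle is $I_1TM_b$, so $|\alpha_b|_g=|Y^\perp|$. Now $|\alpha_b|_g^2\,\omega_3^k=k\,\alpha_b\wedge(-\alpha_b\circ I_3)\wedge\omega_3^{k-1}$ is a product of closed forms, so its integral is unchanged if $\omega_3$ is replaced by $\omega_b$. Hence
\[
\int|Y^\perp|^2dv_b=2K(b).
\]
On the compact set $\{\rho=1\}$ we have $|Y^\perp|\approx1$, because $g(Y^\perp,\nabla\rho)=1$ there. This proves $K\approx\rho^2$.

By \eqref{eq:potential}, the derivative of $\int_{M_b}\mu\,\omega_3^k$ as $b$ moves along the flow is
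\[
\int_{M_b}\big(|Y|^2\omega_3^k+k\mu\,dd^c\mu\wedge\omega_3^{k-1}\big)=\int_{M_b}|Y^\perp|^2\omega_3^k=2VK(b).
\]
So $\int\mu\,dv_b-K(b)$ is constant along the flow. It is bounded on $\{\rho\le1\}$, hence everywhere.

Finally, let $Z$ be the invariant vector field dual to $\alpha_b$ for the flat metric. Then $2K=\alpha_b(Z)\le|Y|\,|Z|_g$ at every point, and $\int|Z|_g^2dm_b=2K$. Cauchy--Schwarz gives the last claim.
\end{proof}

\begin{lemma}\label{lem:JN}
Put $f_b=\int f\,dm_b$. Then $m_b\{|f-f_b|>s\}\lesssim e^{-cs/D_b}$ for all $s>0$, uniformly in $b\in B^\circ$.
\end{lemma}
\begin{proof}
Work on the universal cover $\C^k$ of $M_b$, with balls $U_s$ of radius $s$ for the flat metric. By Lelong's monotonicity formula, $s^{2-2k}\int_{U_s}\omega_3\wedge\omega_b^{k-1}$ is non-decreasing in $s$. The Voronoi cells of the lattice have diameter at most $2D_b$, and on each cell $\omega_3\wedge\omega_b^{k-1}$ and $\omega_b^k$ have the same integral. So the monotone quantity is $\lesssim D_b^2$ for $s\le10D_b$.

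As $f$ is Lipschitz, $df\wedge d^cf\lesssim\omega_3$. Hence $\int_{U_s}|df|^2_{\omega_b}\omega_b^k\lesssim D_b^2s^{2k-2}$. By the Poincar\'e inequality, the mean oscillation of $f$ on every such ball is $\lesssim D_b$. Apply the John--Nirenberg inequality \cite{JN} on a ball of radius $3D_b$. A fixed fraction of this ball is a union of whole cells, so we obtain the claimed bound with some constant in place of $f_b$. That bound forces the constant to be $f_b+O(D_b)$.
\end{proof}

To control the fibres near the discriminant, we use the flow-invariant function
\[
\lambda=2+\big|\log(|\delta|/\rho^{\deg\delta})\big|,
\]
where the degree is taken with respect to the weights $d_i$.

\begin{lemma}\label{lem:degeneration}
The following hold.
\begin{enumerate}
\item $D_b\lesssim\lambda(b)^C$.
\item $\vol\{\rho\le R,\ \lambda>s\}\lesssim R^ne^{-cs}$.
\item If $\rho(b)\ge1$, then $dv_b/dm_b\lesssim\rho(b)^ne^{C\lambda(b)}\sup_{M_b}|d\pi|^{2k}$.
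\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume $\rho(b)=1$. Resolve $B$ so that the complement of $B^\circ$ has normal crossings, and cover the preimage of $\{\rho=1\}$ by finitely many polydiscs, each relatively compact in a larger one. The flat metric on $H_1(M_b,\R)$ is the Hodge metric of a polarized real variation of weight one. By the Schwarz lemma for the period map to Siegel space, the logarithm of the length of a flat section is Lipschitz for the Poincar\'e metric of the larger punctured polydisc. So on each angular sector a fixed basis of the lattice has lengths $\lesssim\prod(2+|\log|z_i||)^C\lesssim\lambda^{C}$, where $z_i$ are the local equations of the boundary. The diameter is at most the sum of these lengths.

(2) By homogeneity it suffices to work on $\{\frac12\le\rho\le1\}$. There a small negative power of $|\delta\circ\pi|$ is integrable.

(3) Put $\beta=dd^c|b|^2$ on $\C^N$, and $\mathcal J=\pi^*\beta^k\wedge\omega_3^k/\vol\lesssim|d\pi|^{2k}$. By \eqref{eq:haar}, $dv_b/dm_b=\mathcal J/\mathcal J_b$, where $\mathcal J_b=\int\mathcal J\,dm_b$ satisfies $\mathcal J_b\,\nu=V\beta^k|_{B^\circ}$. Up to a constant, $\mathcal J$ is the sum of the squared norms of the $k\times k$ minors of $d\pi$. These have no common zero where $\delta\circ\pi\neq0$, so the Nullstellensatz gives $\mathcal J\gtrsim|\delta\circ\pi|^C$ on $\{\rho=1\}$. For $t\ge0$ the flow increases $\beta^k$ and multiplies $\nu$ by $e^{nt}$. Hence $\mathcal J_b\gtrsim\rho^{-n}e^{-C\lambda}$.
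\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:infinity}]
Fix $0<\eta<1/4$ so small that $\lambda\le\rho^\eta$ implies $D_b\lesssim\rho^{1/4}$. Call $x\in M_b$ \emph{good} if $b\in B^\circ$ and
\[
\lambda(b)\le\rho(b)^\eta,\qquad|f(x)-f_b|\le\rho(b)^{1/2}.
\]
Let $\Sigma$ be the set of points that are not good. By \eqref{eq:haar} and Lemmas \ref{lem:JN} and \ref{lem:degeneration}, $\Sigma\cap\{R\le\rho\le2R\}$ has volume $\lesssim R^ne^{-cR^\eta}$. Thus, for all $a,a'\ge0$ and $R\ge1$,
\begin{equation}\label{eq:bad}
\int_{\Sigma\cap\{\rho\ge R\}}\rho^a\le C_{a,a'}R^{-a'}.
\end{equation}
Following the flow backwards from $x$ to $\{\rho\le1\}$, and using \eqref{eq:gradient} and the monotonicity of $f$, gives $d(x_0,x)\lesssim f(x)\log(2+\rho(x))$. So by (BG)
\begin{equation}\label{eq:balls}
\vol\mathbb B(x,s)\gtrsim s^{2n}\big(f(x)\log(2+\rho(x))\big)^{-2n},\qquad s\le1 .
\end{equation}

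\emph{Step 1: $\rho\lesssim f$.} Lemma \ref{lem:K}, \eqref{eq:gradient} and Lemma \ref{lem:JN} give
\[
\rho(b)^2\lesssim\int f^2dm_b\lesssim f_b^2+D_b^2 .
\]
Hence $\rho\lesssim f$ at all good points. Now let $x$ be arbitrary, and put $T=f(x)$ and $R=\rho(x)$. On $\mathbb B(x,1)$ we have $f\lesssim T$, so $\rho\lesssim T$ there outside $\Sigma\cap\{\rho\ge T\}$. By (MV), \eqref{eq:bad} and \eqref{eq:balls},
\[
|\pi_i(x)|^2\lesssim T^{2d_i}+\log^{2n}(2+R).
\]
So $R\lesssim T+\log^C(2+R)$, which gives $R\lesssim T$.

It follows that $|\pi_i|\lesssim(1+\rho(x))^C$ on $\mathbb B(x,1)$. By (CY),
\begin{equation}\label{eq:dpi}
|d\pi|\lesssim(1+\rho)^C .
\end{equation}

\emph{Step 2: $|f-\sqrt K|\lesssim\rho^{1/2}$ at good points.} Let $\lambda(b)\le\rho(b)^\eta$. By Lemma \ref{lem:degeneration}(3) and \eqref{eq:dpi}, $dv_b/dm_b\lesssim\exp(C\rho^\eta)$. Since $\eta<1/4$, Lemma \ref{lem:JN} gives
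\[
v_b\{|f-f_b|>\rho^{1/2}\}\lesssim\exp(-c\rho^{1/4}).
\]
As $f\lesssim\rho^C$ on $M_b$, we obtain $\|f-f_b\|_{L^2(v_b)}\lesssim\rho^{1/2}$. But $\|f\|^2_{L^2(v_b)}=K+O(1)$ by Lemma \ref{lem:K}. So $|f_b-\sqrt K|\lesssim\rho^{1/2}$, and the claim follows.

\emph{Step 3: $f\lesssim1+\rho$.} Let $R=\rho(x)$ be large. By \eqref{eq:dpi} there is a fixed $C_1$ such that $R/2\le\rho\le2R$ on $\mathbb B(x,R^{-C_1})$. By \eqref{eq:balls} this ball has volume $\gtrsim R^{-C}$, so by \eqref{eq:bad} it contains a good point. Since $f$ is Lipschitz, Step 2 gives $f(x)\lesssim R$.

Thus $f\approx1+\rho$. Integrating $|Y|\lesssim1+\rho$ along the flow gives $d(x_0,\cdot)\lesssim1+\rho$, and $f\lesssim1+d(x_0,\cdot)$ because $f$ is Lipschitz. This proves the first assertion. In particular $\vol\mathbb B(x_0,R)\approx R^n$ for $R\ge1$.

\emph{Step 4: the gradient estimate.} Put $G=\mu-K\circ\pi$ and $Q=|\nabla\mu|^2-2\mu$. Step 2 and \eqref{eq:bad} give, for $R\ge1$,
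\[
\int_{\rho\le R}|G|\lesssim R^{n+3/2}.
\]
Bochner's formula reads $\Delta|\nabla\mu|^2=2|\Hess\mu|^2$. Testing it against a cutoff $\chi(\mu/R^2)$, whose Laplacian is $O(R^{-2})$, gives $\int_{\rho\le R}|\Hess\mu|^2\lesssim R^n$. Since $|YQ-2Q|\lesssim\mu(1+|\Hess\mu|)$, we get
\[
\int_{\rho\le R}|YQ-2Q|\lesssim R^{n+2}.
\]
Now $\frac{d}{dt}(e^{-2t}G\circ\Phi_t)=e^{-2t}Q\circ\Phi_t$. By Taylor's formula, for $0<\tau\le1$,
\[
\tau|Q|\le|G|+|G\circ\Phi_\tau|+\tau\int_0^\tau|YQ-2Q|\circ\Phi_t\,dt .
\]
Integrating over $\{\rho\le R\}$ with $\tau=R^{-1/4}$ gives $\int_{\rho\le R}|Q|\lesssim R^{n+7/4}$.

Let $R=f(x)$ and $s=R^{1-\epsilon}$, with $\epsilon=1/(16n)$. The function $(|\nabla\mu|^2-2\mu(x))_+$ is subharmonic, and on $\mathbb B(x,s)$ it is at most $|Q|+CRs$. By (BG), $\vol\mathbb B(x,s)\gtrsim(s/R)^{2n}R^n$. So (MV) gives
\[
Q(x)\le C\big(R^{2n\epsilon+7/4}+R^{2-\epsilon}\big)\lesssim R^{2-\epsilon}.
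\]
This is \eqref{eq:sharp} with $\kappa=\epsilon/2$.
\end{proof}

\subsection{The affine structure}

In this section all complex-analytic notions refer to $I_1$.

\begin{proposition}\label{prop:affine}
Part (1) of Theorem \ref{thm:main} holds. Moreover, the function $r$ attached to $X$ in Section \ref{sec:weight} satisfies $r\approx f$.
\end{proposition}
\begin{proof}
Choose $C'$ larger than the constant in \eqref{eq:sharp}. Define $\Theta$ on $[1,\infty)$ by
\[
\Theta(1)=\Theta'(1)=1,\qquad \Theta''(s)/\Theta'(s)=-(2s+C's^{1-\kappa})^{-1}.
\]
Then $\Theta'(s)\approx s^{-1/2}$, so $\varphi=\Theta(\mu)\approx f$. Since $\Theta''<0$, equations \eqref{eq:potential} and \eqref{eq:sharp} give
\[
0<(\Theta'+\Theta''|\nabla\mu|^2)\,\omega_1\le dd^c\varphi\le\Theta'\omega_1 .
\]
So $\varphi$ is a strictly psh exhaustion of linear growth.

A cutoff $\chi(\mu/T^2)$ satisfies $|dd^c\chi|\lesssim T^{-2}$. Let $S$ be a smooth closed positive $(n-p,n-p)$-form, and $u$ a smooth psh function with $0\le u\lesssim f$. Integration by parts gives the Chern--Levine--Nirenberg inequality
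\begin{equation}\label{eq:CLN}
\int_{f<T}S\wedge dd^cu\wedge\omega_1^{p-1}\lesssim T^{-1}\int_{f<2T}S\wedge\omega_1^p .
\end{equation}
We apply it $n$ times and use $\vol\{f<T\}\lesssim T^n$. For any such functions $u_1,\dots,u_n$ this gives
\begin{equation}\label{eq:mass}
\int_Mdd^cu_1\wedge\dots\wedge dd^cu_n<\infty .
\end{equation}

In particular $\int_M(dd^c\varphi)^n<\infty$. As $\omega_1$ is Ricci-flat, the Ricci form of $dd^ce^\varphi$ is $-dd^c\psi$, where $\psi$ is a positive constant times $\log\big((dd^ce^\varphi)^n/\omega_1^n\big)$. We have $\psi\le C\varphi+C$ because $dd^ce^\varphi\lesssim e^\varphi\omega_1$. The cohomology of $M$ is finite-dimensional since $(M,I_3)$ is a variety. So Theorem \ref{thm:demailly} gives an affine variety $X$ whose coordinate ring contains the ring $\mathcal A$ of holomorphic functions of exponential growth.

\emph{The coordinate ring is $\mathcal A$.} The canonical bundle has a parallel trivialization, so H\"ormander's $L^2$ estimate applies to functions \cite[Chapter VIII]{Dem2}. Use the weight $a\varphi$, with $a$ large, plus cut-off logarithmic poles at two given points. We obtain a holomorphic $h$ that separates these points and has $\int|h|^2e^{-a\varphi}<\infty$. By (MV) and \eqref{eq:balls}, $h\in\mathcal A$. By Noetherianity, finitely many elements of $\mathcal A$ define an injective morphism on $X$, which is birational onto its image. So every regular function is of the form $h=h_1/h_2$ with $h_1,h_2\in\mathcal A$.

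On $\mathbb B(x_0,4R)$ the function $u=CR-\log|h_2|$ is non-negative and superharmonic, and $u\lesssim R$ at a fixed point where $h_2\ne0$. By (WH), $\avg_{\mathbb B(x_0,2R)}u^p\lesssim R^p$. Since $\log_+|h|$ is subharmonic and at most $CR+u$, (MV) gives $\log_+|h|\lesssim R$ on $\mathbb B(x_0,R)$. Hence $h\in\mathcal A$. In particular $r\lesssim f$.

\emph{The bound $f\lesssim r$.} Let $q:X\to\C^n$ be a finite morphism, and let $u=q_*\varphi$ be the sum of $\varphi$ over its fibres. This is a positive continuous psh function. By \eqref{eq:mass}, applied to $\varphi$ and $n-1$ copies of $\log(1+|q|^2)$,
\[
\int_{\C^n}dd^cu\wedge\big(dd^c\log(1+|z|^2)\big)^{n-1}<\infty .
\]
By the Lelong--Jensen formula, the mean of $u$ on the sphere $|z|=s$ is $O(\log s)$. As $u$ is positive and subharmonic, $u\lesssim\log(2+|z|)$. Therefore $f\approx\varphi\lesssim\log(2+|q|)\lesssim r$.

\emph{The symplectic form.} Put $\Omega_1=\omega_2+\mathrm i\omega_3$. Applying \eqref{eq:CLN} $n-2$ times with $u=r$, starting from $S=\Omega_1\wedge\overline\Omega_1$, gives
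\[
\int_{r<T}|\Omega_1|^2_{\omega_0}\,\omega_0^n\lesssim T^2 .
\]
So $\Omega_1\otimes\prod s_i$ is square integrable on $\overline X$, and extends holomorphically. A closed form with at most simple poles along $E$ is logarithmic, and it is algebraic by GAGA.
\end{proof}

\section{The growth of local Hodge norms}\label{sec:norms}

\subsection{Changing the K\"ahler potential}

In this subsection $M$ is any complex manifold of dimension $n$.

\begin{definition}
Let $U\subset M$ be open and relatively compact, and let $\omega$ be a K\"ahler form near $\overline U$. For $\xi\in H^j(M,\R)$ put
\[
\|\xi\|^2_{U,\omega}=\inf_u\int_U|u|^2_\omega\vol_\omega ,
\]
where $u$ runs over the smooth closed forms on $M$ that represent $\xi$. A \emph{cutoff of width $L$} for $(U,\omega)$ is a smooth compactly supported function $\chi:U\to[0,1]$ with $|d\chi|_\omega\le1/L$.
\end{definition}

This norm depends on $\omega$ only through its Riemannian metric, and it increases with $U$. Uniformly equivalent metrics give comparable norms, and $\|\xi\|^2_{U,T\omega}=T^{n-j}\|\xi\|^2_{U,\omega}$. If $\sigma$ is closed and compactly supported in $U$, then
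\begin{equation}\label{eq:duality}
\Big|\int_M\xi\wedge\sigma\Big|\le\|\xi\|_{U,\omega}\,\|\sigma\|_{L^2(\omega)} .
\end{equation}

\begin{lemma}\label{lem:comparison}
Let $\chi$ be a cutoff of width $L$ for $(U,\omega)$. Let $\psi$ be a smooth function supported in $\{\chi=1\}$, with $\omega+dd^c\psi>0$. Then
\[
\|\xi\|^2_{U,\omega+dd^c\psi}\le\exp\big(20L^{-2}\sup|\psi|\big)\,\|\xi\|^2_{U,\omega}.
\]
\end{lemma}
\begin{proof}
Put $\omega_s=\omega+s\,dd^c\psi$ and $\mathcal N(s)=\|\xi\|^2_{U,\omega_s}$ for $0\le s\le1$. The cutoff has width $L$ for every $\omega_s$, since $d\chi=0$ on the support of $\psi$. The number $\mathcal N(s)$ is the minimum of a smooth family of equivalent Hilbert norms on a fixed closed affine subspace of $L^2(U)$. So $\mathcal N$ is differentiable, and $\mathcal N'(s)$ is the variation of the squared norm of the minimizer $u$, with $u$ held fixed. The minimizer is closed and coclosed in $U$, hence smooth.

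From now on all operators refer to $\omega_s$. Let $\mathcal V(h;v)$ denote the first variation of $\int|v|^2\vol$ when the metric varies by a compactly supported symmetric tensor $h$. Our variation is $\Hess\psi+I^*\Hess\psi$. Since $I$ is a pointwise isometry,
\[
\mathcal N'(s)=\mathcal V(\Hess\psi;u)+\mathcal V(\Hess\psi;I^*u).
\]
We have $2\Hess\psi=\mathcal L_{\nabla\psi}g$. Diffeomorphism invariance and Cartan's formula give, for any real form $v$,
\begin{align*}
\mathcal V(\Hess\psi;v)&=-\int\langle\mathcal L_{\nabla\psi}v,v\rangle
=-\int\big(\langle dv,d\psi\wedge v\rangle+\langle v,d\psi\wedge d^*v\rangle\big)\\
&=\int\psi\big(|dv|^2-|d^*v|^2-\langle d^*dv,v\rangle+\langle dd^*v,v\rangle\big).
\end{align*}
This vanishes for $v=u$. For $v=I^*u$ we have $(dd^*+d^*d)v=0$, because the Hodge Laplacian of a K\"ahler metric commutes with $I^*$. Therefore
\begin{equation}\label{eq:variation}
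\mathcal N'(s)=\int\psi\big(|dv|^2-|d^*v|^2-2\langle d^*dv,v\rangle\big),\qquad \int_U|v|^2=\mathcal N(s).
\end{equation}
Pairing the equation $(dd^*+d^*d)v=0$ with $\chi^2v$ gives
\[
\int\chi^2(|dv|^2+|d^*v|^2)\le4\int|d\chi|^2|v|^2\le4L^{-2}\mathcal N .
\]
The form $dv$ solves the same equation. The same estimate with the cutoff $\chi^2$ gives
\[
\int\chi^4|d^*dv|^2\le16L^{-2}\int\chi^2|dv|^2\le64L^{-4}\mathcal N .
\]
Inserting both bounds in \eqref{eq:variation} yields $|\mathcal N'|\le20L^{-2}\sup|\psi|\,\mathcal N$. Now integrate in $s$.
\end{proof}

When $U=M$ is compact we may take $\chi=1$ and $L=\infty$. The norm then depends only on the K\"ahler class.

\begin{corollary}\label{cor:gluing}
Let $\omega$ and $\omega'=\omega+dd^c\psi$ be K\"ahler near $\overline U$, and let $U'\subset U$ be open. Suppose that $\psi>0$ on $\overline{U'}$, and that some cutoff of width $L$ for $(U,\omega)$ equals $1$ on a neighbourhood of $\overline U\cap\{\psi\ge0\}$. Then
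\[
\|\xi\|^2_{U',\omega'}\le\exp\big(20L^{-2}\sup_U\psi\big)\,\|\xi\|^2_{U,\omega}.
\]
\end{corollary}
\begin{proof}
Let $\theta$ be a smooth convex function equal to $\max(s,0)$ for $|s|\ge\epsilon$. Then
\[
\omega+dd^c\theta(\psi)=(1-\theta')\omega+\theta'\omega'+\theta''d\psi\wedge d^c\psi>0 .
\]
For small $\epsilon$ this form equals $\omega'$ on $U'$, and Lemma \ref{lem:comparison} applies to $\theta(\psi)$.
\end{proof}

\subsection{Growth and the perverse filtration}

We return to a conical HK integrable system. Fix $0\neq\xi\in H^j(M,\Q)$, and let $\mathcal N_\xi(R)$ be the infimum in Theorem \ref{thm:main}(3). By Propositions \ref{prop:infinity} and \ref{prop:affine}, balls about $x_0$ are comparable to the sublevel sets of each of $\rho$, $f$ and $r$.

\begin{proposition}\label{prop:P}
For large $R$ we have $\mathcal N_\xi(R)\approx R^{2\ell(\xi)}$.
\end{proposition}
\begin{proof}
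We work in $I_3$. Put $\ell=\ell(\xi)$, and $z=e^{2t}$ for $t\ge1$. By \eqref{eq:potential} and Proposition \ref{prop:infinity},
\[
\omega^t:=\Phi_t^*\omega_3=\omega_3+dd^c\psi_t,\qquad\psi_t=\int_0^t\mu\circ\Phi_s\,ds,\qquad z\rho^2\lesssim\psi_t\lesssim z(1+\rho^2).
\]
Since $\Phi_t$ acts trivially on cohomology, $\|\xi\|_{U,\omega^t}=\|\xi\|_{\Phi_tU,\omega_3}$. It therefore suffices to prove $\|\xi\|^2_{U,\omega^t}\gtrsim z^\ell$ for one bounded set $U$, and $\|\xi\|^2_{U,\omega^t}\lesssim z^\ell$ for one neighbourhood $U$ of $\pi^{-1}(0)$.

\emph{Lower bound.} Let $p:\C^N\to\C^\ell$ be a general affine map, and put $F=p\circ\pi$. Then $0$ is a regular value of $F$, and $\xi$ is non-zero on $S=F^{-1}(0)$. Choose a closed compactly supported form $\sigma_0$ on $S$ with $\int_S\xi\wedge\sigma_0\ne0$. Trivialize $F$ near its support, and extend $\sigma_0$ by pullback. Let $\beta$ be a top-degree form of integral $1$ on $\C^\ell$, supported near $0$. Then $\sigma=F^*\beta\wedge\sigma_0$ is closed, is supported in some $U'=\{\rho<a\}$, and satisfies $\int_M\xi\wedge\sigma\ne0$.

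For a fixed $\epsilon>0$ let $\omega'=\omega_3+\epsilon z\,dd^c|F|^2$. On $U'$ we have $|dF|_{\omega'}\lesssim z^{-1/2}$, so $|\sigma|^2_{\omega'}\lesssim z^{-2\ell}$. Also $\vol_{\omega'}\lesssim z^\ell\vol$, because $dd^c|F|^2$ has rank at most $\ell$. By \eqref{eq:duality},
\[
\|\xi\|^2_{U',\omega'}\gtrsim z^\ell .
\]
Write $\omega'=\omega^t+dd^c\psi$ with $\psi=\epsilon z|F|^2-\psi_t+Az$. We choose the constants in the following order, independently of $t$. Take $A$ so that $\psi_t<Az$ on $\overline{U'}$. Take $a_1$ so that $\psi_t>(A+1)z$ for $\rho\ge a_1$. Take a function of $z^{-1}\mu\circ\Phi_t$ which equals $1$ on $\{\rho\le a_1+1\}$ and is supported in some $U=\{\rho<a_2\}$. By \eqref{eq:gradient} it is a cutoff of width $\gtrsim\sqrt z$ for $\omega^t$. Finally take $\epsilon$ so that $\epsilon|F|^2\le1$ on $\overline U$. Corollary \ref{cor:gluing} now applies with $\sup_U\psi\lesssim z$, and gives $\|\xi\|^2_{U,\omega^t}\gtrsim z^\ell$.

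\emph{Upper bound.} Put $U'=\{|\pi|<1\}$, $U=\{|\pi|<4\}$ and $\omega=\omega_3+Az\,dd^c|\pi|^2$. Then $\omega^t=\omega+dd^c\psi$ with $\psi=\psi_t-Az(|\pi|^2-2)$. For a large fixed $A$, this function is positive on $\overline{U'}$ and negative on $\{2\le|\pi|\le4\}$. A fixed function of $|\pi|$, equal to $1$ for $|\pi|\le3$, is a cutoff of width $\gtrsim\sqrt z$ for $\omega$. By Corollary \ref{cor:gluing},
\[
\|\xi\|^2_{U',\omega^t}\lesssim\|\xi\|^2_{U,\omega}.
\]
The flow contracts $M$ towards the projective variety $\pi^{-1}(0)$, so the two have the same cohomology. Since $M$ is smooth, this cohomology is pure, and $H^*(\overline M)\to H^*(M)$ is surjective \cite{Del}. Let $\bar\xi$ and $\overline\Lambda$ be given by Lemma \ref{lem:extension}. Let $\bar\omega$ be a K\"ahler form on $\overline M$, and $\beta_0$ the Fubini--Study form. On $U$, the forms $\omega$ and $\bar\omega+z\bar\pi^*\beta_0$ are equivalent uniformly in $z$. So it is enough to bound the norm of $\bar\xi$ on $\overline M$ for the K\"ahler class $[\bar\omega]+z\bar\pi^*[\beta_0]$, and we may use any K\"ahler form in that class.

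By properness, $\bar\xi$ has a representative $u$ that vanishes on $\bar\pi^{-1}(O)$, for some neighbourhood $O$ of $\overline\Lambda$. In homogeneous coordinates $y$, let $y'$ be the $\ell+1$ linear forms that define $\overline\Lambda$. Let $\beta_1$ be $dd^c$ of a regularized maximum of $\log|y'|^2$ and $\log|y|^2-A'$. It is smooth, semipositive and cohomologous to $\beta_0=dd^c\log|y|^2$. For large $A'$ it equals $dd^c\log|y'|^2$ outside $O$, so it has rank at most $\ell$ there. (If $\overline\Lambda$ is empty, take $\beta_1=\beta_0$.) On the support of $u$, the volume form of $\bar\omega+z\bar\pi^*\beta_1$ is therefore $\lesssim z^\ell\bar\omega^n$, while the pointwise norm of $u$ is at most $|u|_{\bar\omega}$. Hence the squared norm of $\bar\xi$ is $\lesssim z^\ell$.
\end{proof}

\subsection{Growth and the weight filtration}

Let $w$ be minimal with $\xi\in W_wH^j(X,\Q)$, and put $m=w-j\ge0$.

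\begin{proposition}\label{prop:W}
For large $R$ we have $\mathcal N_\xi(R)\approx R^{n+w-2j}$.
\end{proposition}
\begin{proof}
We work in $I_1$, with the notation of Section \ref{sec:weight}. Recall that $\omega_1=dd^c\mu$, and fix $A$ with $A^{-1}r^2<\mu<Ar^2$. Let $T$ be large and $U'=\{r<T\}$.

\emph{Upper bound.} Put $U=\{r<4T\}$ and
\[
\omega=A\,dd^c(r^2+Tr)=A(2r+T)\omega_0+2A\,dr\wedge d^cr .
\]
Then $\omega_1=\omega+dd^c\psi$ with $\psi=\mu-A(r^2+Tr-2T^2)$. This function is positive for $r\le T$, negative for $r\ge2T$, and $\lesssim T^2$ on $U$. A fixed function of $r/T$ is a cutoff of width $\gtrsim T$ for $\omega$. On $U$ the form $\omega/T$ is uniformly equivalent to $\omega''=\omega_0+T^{-1}dr\wedge d^cr$. So Corollary \ref{cor:gluing} gives
\[
\|\xi\|^2_{U',\omega_1}\lesssim T^{n-j}\|\xi\|^2_{U,\omega''}.
\]
Passing from $\omega_0$ to $\omega''$ stretches one complex direction. Expand a form $u$ in an $\omega_0$-unitary coframe whose first element $e_1$ is proportional to $\partial r$. Only the components containing neither $e_1$ nor $\bar e_1$ contribute more to $|u|^2\vol$ after the stretching, and they all survive in $\partial r\wedge u$. Hence
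\[
|u|^2_{\omega''}\vol_{\omega''}\lesssim\big(|u|^2_{\omega_0}+T^{-1}|\partial r\wedge u|^2_{\omega_0}\big)\vol_{\omega_0}.
\]
By (W1) we may represent $\xi$ by a form $u$ with at most $m$ logarithmic poles. It is complex, but its real part also represents $\xi$. The form $\partial r\wedge u$ has at most $m+1$ logarithmic poles. On $U$ we have $|s_i|\ge e^{-CT}$, so each pole contributes a factor $O(T)$ to the integral. Thus $\|\xi\|^2_{U,\omega''}\lesssim T^m$, and $\|\xi\|^2_{U',\omega_1}\lesssim T^{n-j+m}$.

\emph{Lower bound.} Write $T\omega_0=\omega_1+dd^c\psi$ with $\psi=Tr-\mu+AT^2$. This function is positive on $\overline{U'}$, is $\lesssim T^2$, and is negative for $\mu\ge A_1T^2$ if $A_1$ is a large constant. Put $U=\{\mu<3A_1T^2\}$. By \eqref{eq:gradient}, a fixed function of $\mu/T^2$ is a cutoff of width $\gtrsim T$ for $\omega_1$. So Corollary \ref{cor:gluing} gives
\[
\|\xi\|^2_{U,\omega_1}\gtrsim T^{n-j}\|\xi\|^2_{U',\omega_0}.
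\]
It remains to show that $\|\xi\|^2_{U',\omega_0}\gtrsim T^m$.

By (W3) there is a class $\xi'\in W_{2n-j-m}H_c^{2n-j}(X)$ that pairs non-trivially with $\xi$. Represent it as in (W2) by a cocycle $\gamma$ with $\gamma_I=0$ for $|I|<m$. Let $\tau_i$ be a fixed function of $r_i/T$, equal to $1$ for $r_i\le\epsilon T$ and to $0$ for $r_i\ge2\epsilon T$. For $I=\{i_1<\dots<i_p\}$ put
\[
e_I=\Big(\prod_{i\notin I}\tau_i\Big)\,d\tau_{i_1}\wedge\dots\wedge d\tau_{i_p},\qquad\sigma_T=\sum_Ie_I\wedge\gamma_I .
\]
For small $\epsilon$ every $e_I$ has compact support in $U'$. Its support approaches $E_I$ as $T\to\infty$, so $\sigma_T$ is defined for large $T$.

We have $de_I=\sum_{i\notin I}\pm e_{I\cup\{i\}}$, with the \v Cech signs. So $\gamma\mapsto\sigma_T$ takes the differential of $\mathcal C$ to $d$. It also fixes any given compactly supported form on $X$ once $T$ is large. Since $\gamma$ differs from such a form by a coboundary, $\sigma_T$ is closed and represents $\xi'$.

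Finally, $|d\tau_i|_{\omega_0}\lesssim(T|s_i|)^{-1}$, and $d\tau_i$ is supported in $\{\epsilon T\le r_i\le2\epsilon T\}$. Hence $\|e_I\|^2_{L^2(\omega_0)}\lesssim T^{-|I|}$, and $\|\sigma_T\|^2_{L^2(\omega_0)}\lesssim T^{-m}$. The claim follows from \eqref{eq:duality}.
\end{proof}

\subsection{Proof of the main theorem}

Part (1) is Proposition \ref{prop:affine}, and part (3) is Proposition \ref{prop:P} together with \eqref{eq:level}. For part (2), let $0\ne\xi\in H^j(M,\Q)$. Let $m$ and $w$ be minimal with $\xi\in P_m$ and $\xi\in W_w$. The exponents in Propositions \ref{prop:P} and \ref{prop:W} must agree, so
\[
2(k+m-j)=n+w-2j .
\]
As $n=2k$, this says $w=2m$. Hence $P_m=W_{2m}=W_{2m+1}$. \qed

\begin{corollary}
For a conical HK integrable system, $P_a\cup P_b\subset P_{a+b}$. Furthermore, the affine variety $X$ satisfies curious hard Lefschetz: for every $\pi$-ample class $\eta$ and all $i\ge0$,
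\[
\eta^i:\mathrm{Gr}^W_{n-2i}H^j(X,\Q)\xrightarrow{\ \sim\ }\mathrm{Gr}^W_{n+2i}H^{j+2i}(X,\Q).
\]
\end{corollary}
\begin{proof}
The weight filtration is multiplicative \cite{Del}, and the perverse filtration satisfies relative hard Lefschetz \cite{BBD}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The flat case}
Let $M$ be the cotangent bundle of a $k$-dimensional abelian variety, with a flat HK metric and the projection to a cotangent space. Then $X=(\C^\times)^{2k}$. The characters grow exponentially, and are the semi-flat Darboux coordinates of \cite{GMN}. A non-zero class of degree $j$ has perversity $j$ and weight $2j$. Its squared norm grows like the volume $R^{2k}$, as Theorem \ref{thm:main}(3) asserts.

\subsection{Hitchin systems}
Let $M$ be the moduli space of stable Higgs bundles of coprime rank and degree on a curve of genus at least two, with or without fixed determinant. It satisfies Definition \ref{def:system}, and $\mu-1$ is a constant multiple of the squared $L^2$ norm of the Higgs field $\phi$ \cite{Hit,Sim}.

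Here $X$ is the twisted character variety $M_{\mathrm B}$. Indeed, the Hitchin equations give $\Delta|\phi|^2\ge-C|\phi|^2$ on the curve, so $\sup|\phi|\lesssim\sqrt\mu$. The holonomy along a fixed loop therefore has norm at most $e^{C\sqrt\mu}$, and the trace functions have exponential growth. So the identity map $X\to M_{\mathrm B}$ is a bijective morphism of smooth varieties, hence an isomorphism.

Theorem \ref{thm:main} thus contains the $P=W$ theorems for $\mathrm{GL}_r$ \cite{MS,HMMS} and $\mathrm{SL}_r$ \cite{OAI} as special cases. The same argument identifies $X$ with the Betti space of any tame or wild moduli space which satisfies Definition \ref{def:system} and whose Betti coordinates have exponential growth.

\section{Relation to special Joyce structures}\label{sec:joyce}

When $[\omega_3]$ is integral on the fibres, the restriction of a conical HK integrable system to $B^\circ$ is an algebraic integrable system with a compatible HK structure, in the sense of \cite[Section 5]{Tul}. The base $B^\circ$ is then special K\"ahler \cite{Fre}, and the flow $\Phi_t$ gives it an Euler vector field. Up to normalization, the function $K$ of Lemma \ref{lem:K} is the squared length of this vector field, which is the moment map of the semi-flat metric. Step 2 of Proposition \ref{prop:infinity} says that completeness forces the true moment map to be asymptotic to the semi-flat one, outside a set of rapidly decaying volume.

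Suppose that over $B^\circ$ the metric comes from a special Joyce structure $\mathcal A^\zeta$. The image of $\mathcal A^\zeta$ is the $(0,1)$-distribution of $I_\zeta$, and the $I_\zeta$ with $|\zeta|=1$ are the complex structures orthogonal to $I_3$. For these $\zeta$, Theorem \ref{thm:main} describes the global solutions of the linear system defined by $\mathcal A^\zeta$. The smooth functions on $M$ of exponential growth that are annihilated by $\mathcal A^\zeta$ form a finitely generated algebra, and $M$ is its spectrum. The weight filtration of this spectrum depends only on the map $\pi$.

\end{document}
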